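\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pa}{\mathfrak a}
\newcommand{\pb}{\mathfrak b}
\newcommand{\fol}{\mathcal F}
\newcommand{\So}{\mathcal S_0}
\newcommand{\Haus}{\mathcal H}
\newcommand{\DeltaPerp}{\Delta^{\perp}}
\newcommand{\dF}{\operatorname{dist}_{\mathcal F}}
\DeclareMathOperator{\Abn}{Abn}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[The analytic minimal rank Sard theorem]{A short proof of the analytic minimal rank Sard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Belotto da Silva, Parusi\'nski and Rifford proved that an analytic distribution satisfies the minimal rank Sard conjecture when its abnormal foliation is splittable. We give a short proof of their theorem, based on cell decomposition and the area formula. We also show, by a polynomial example of corank one on $\R^9$, that the splittability hypothesis cannot be omitted.
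\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the \emph{minimal rank Sard conjecture} of sub-Riemannian geometry. Let $\Delta$ be a bracket generating distribution of rank $m$ on a connected manifold $M$ of dimension $n>m$. The horizontal paths $\gamma:[0,1]\to M$ of class $W^{1,2}$ starting at a point $x$ form a Hilbert manifold. The \emph{rank} of $\gamma$ is the rank at $\gamma$ of the end-point map $\gamma\mapsto\gamma(1)$. It is at least $m$, and $\gamma$ is \emph{singular} if it is less than $n$. The Sard conjecture says that, for every $x$, the end-points of the singular paths form a null set, that is, a set of Lebesgue measure zero. Its minimal rank version says the same of
\[
\Abn^m_\Delta(x):=\bigl\{\gamma(1)\ \big|\ \gamma \text{ is horizontal of rank } m,\ \gamma(0)=x\bigr\}.
\]
The two statements coincide when $m=n-1$.

In dimension three, strong forms of the conjecture were obtained by Zelenko and Zhitomirskii \cite{zz95}, by Belotto da Silva and Rifford \cite{br18}, and, for all analytic distributions, by Belotto da Silva, Figalli, Parusi\'nski and Rifford \cite{bfpr}. In arbitrary dimension, Belotto da Silva, Parusi\'nski and Rifford proved the minimal rank conjecture for generic smooth distributions \cite{bprsmooth}, and for analytic distributions under a hypothesis called \emph{splittability} \cite{bpr}. The general smooth conjecture has since been disproved by Lerario, Rizzi and Tiberio \cite{lrt}, and Wang and Zelenko \cite{wz} have given an equiregular counterexample. Neither example is analytic or of corank one.

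Our purpose is to give a short proof of the main theorem of \cite{bpr}. It uses no result from that paper or from its companion \cite{bprfirst}.

\subsection{Main result}
From now on $M$ and $\Delta$ are real-analytic. Let $\DeltaPerp\subset T^*M$ be the manifold of nonzero covectors which annihilate $\Delta$. Its dimension is $N:=2n-m$. Let $\omega^\perp$ be the restriction to $\DeltaPerp$ of the canonical symplectic form, let $r$ be the maximal rank of $\omega^\perp$, and set
\[
\eta:=(\omega^\perp)^{r/2},\qquad \Sigma:=\{\eta=0\},\qquad \So:=\DeltaPerp\setminus\Sigma .
\]
On the open set $\So$ the closed form $\omega^\perp$ has constant rank $r$, so its kernel is tangent to a foliation $\fol$ of codimension $r$, the \emph{abnormal foliation}. In \cite{bpr}, $\So$ is called the essential domain and $\fol$ is written $\vec{\mathcal K}_{|\So}$. Splittability is recalled in Definition \ref{def:split}.

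\begin{theorem}[{\cite[Theorem 1.1]{bpr}}]\label{thm:main}
Let $M$ and $\Delta$ be real-analytic, and suppose that $\fol$ is splittable with respect to some smooth Riemannian metric $g$ on $\DeltaPerp$. Then $\Abn^m_\Delta(x)$ is a null set for every $x\in M$.
\end{theorem}

The proof in \cite{bpr} works with a complete metric on $\DeltaPerp$ adapted to $\Delta$; here any metric is allowed. One might hope that a simpler proof would also dispense with splittability. The following complement shows that this is impossible.

\begin{theorem}\label{thm:example}
There is a bracket generating distribution $\Delta$ of rank $8$ on $\R^9$, defined by a polynomial $1$-form, such that $\Abn^8_\Delta(0)$ has nonempty interior.
\end{theorem}

In particular the Sard conjecture fails in the analytic category, a case left open in \cite{lrt}.

\subsection{Splittable foliations}
A \emph{local transverse section} is an open $r$-disc smoothly embedded in $\So$ and transverse to $\fol$. The next definition is \cite[Definition 1.3]{bpr}.

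\begin{definition}\label{def:split}
The foliation $\fol$ is \emph{splittable} with respect to $g$ if the following holds for all $\ell>0$ and all local transverse sections $T$. Each measurable set $E\subset T$ of positive measure has a measurable subset $F$ of positive measure, no two distinct points of which are joined in a leaf by a smooth path of $g$-length at most $\ell$.
\end{definition}

We keep the geometric idea of \cite{bpr}, which has its origin in \cite{bfpr}. The form $\eta$ is an invariant transverse volume for $\fol$, and it vanishes on $\Sigma$. Leaves which reach $\Sigma$ are shown to pass through sets of arbitrarily small transverse volume, and splittability implies that such leaves are negligible.

The main simplification is in this last implication. In \cite[Lemmas 4.4--4.6]{bpr}, part of a transverse section is carried to the small set by a smooth isotopy, to which Stokes' theorem is applied. Building the isotopy takes a family of auxiliary complete metrics, minimizing geodesics in the leaves, and a study of the cut locus as the leaf varies. We go in the opposite direction, from the small set to the section, and we do not ask for continuity. Splittability makes all short holonomy maps with values in $F$ agree, and the area formula then gives the required inequality.

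\subsection{Witness sets}
The small sets of \cite{bpr} are the \emph{witness transverse sections} of \cite[Section 3]{bpr}; a related construction for Rolle leaves is due to Speissegger \cite{speiss}. The area formula needs neither transversality nor control of the boundary, so a much weaker version is enough for us. As in \cite{bpr}, we obtain it by flowing along the leaves to sets of lower and lower dimension. Our flows preserve the norm of $\eta$. This alone keeps them away from $\Sigma$, and the barrier function and the family of gradient fields used in \cite{bpr} are not needed.

\subsection{Paper structure}
Section \ref{sec:split} contains the holonomy argument and Section \ref{sec:witness} the construction of witness sets. Section \ref{sec:proof} combines them to prove Theorem \ref{thm:main}. Section \ref{sec:example}, on which nothing else depends, proves Theorem \ref{thm:example}.

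\section{Splittable foliations}\label{sec:split}

Let $\dF$ be the Riemannian distance induced by $g$ in the leaves, with value $+\infty$ for points on different leaves. An absolutely continuous path in $\So$ which is almost everywhere tangent to $\fol$ stays in one leaf, and its length bounds the distance $\dF$ between its ends.

Fix a countable regular foliated atlas of $\So$ (see \cite[Section 1.2]{cc}). Thus each chart is a product of open boxes with coordinates $(u,w)\in\R^{N-r}\times\R^r$, its plaques are the sets $\{w=\text{const}\}$, and a plaque of one chart meets at most one plaque of another. In each chart choose a section $T=\{u=\text{const}\}$. By Fubini's theorem, a union of leaves is null in $\So$ if it meets each of these sections in a null set.

The form $\eta$ is closed, and its contraction with any vector tangent to $\fol$ is zero. Hence in each chart
\begin{equation}\label{eq:basic}
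\eta=\lambda(w)\,dw_1\wedge\dots\wedge dw_r,\qquad \lambda \text{ nowhere zero}.
\end{equation}
Call $Y\subset\So$ an \emph{$r$-set} if it is a finite disjoint union of $C^1$ submanifolds of dimension at most $r$. Let $\mu$ be the measure on $Y$ obtained by integrating the absolute value of the restriction of $\eta$ to the $r$-dimensional pieces. On a section $T$, it has the same null sets as Lebesgue measure.

The following lemma is the usual description of holonomy by chains of plaques, with a record of lengths.

\begin{lemma}\label{lem:holonomy}
Let $T$ be one of the chosen sections and let $L>0$. There are countably many open sets $U_j\subset\So$ and smooth maps $f_j:U_j\to T$ such that $f_j^*(\eta_{|T})=\eta$ and, for $\pb\in\So$ and $\pa\in T$,
\[
\dF(\pb,\pa)<L\quad\Longleftrightarrow\quad \pb\in U_j \text{ and } f_j(\pb)=\pa \text{ for some } j .
\]
\end{lemma}

\begin{proof}
Let $j$ run over the finite sequences $(B_0,\dots,B_k)$ of charts in which $B_k$ is the chart of $T$. Consider the paths of length $<L$ which end on $T$ and consist of $k+1$ smooth arcs lying, in this order, in plaques of $B_0,\dots,B_k$. Let $U_j$ be the set of their initial points. Since the atlas is regular, the initial point $\pb$ determines the successive plaques, and so it determines the end-point, which we call $f_j(\pb)$. Every smooth path in a leaf which ends on $T$ can be subdivided in this way, and the equivalence follows.

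Such a path can be moved to nearby plaques with an arbitrarily small change of length, so $U_j$ is open. Locally, $f_j$ is the projection $(u,w)\mapsto w$ of $B_0$ followed by $k$ changes of transverse coordinates. It is therefore smooth, and $f_j^*(\eta_{|T})=\eta$ by \eqref{eq:basic}.
\end{proof}

\begin{proposition}\label{prop:split}
Suppose that $\fol$ is splittable, and let $Y_1,Y_2,\dots$ be $r$-sets with $\mu(Y_k)\to0$. Then the set $\{\pa\in\So\mid\limsup_k\dF(\pa,Y_k)<\infty\}$ is null.
\end{proposition}

\begin{proof}
This set is a union of leaves. So it suffices to show, for each chosen section $T$ and each integer $L\geq1$, that
\[
E:=\{\pa\in T\mid \dF(\pa,Y_k)<L\text{ for all }k\geq L\}
=\bigcap_{k\geq L}\bigcup_j f_j(Y_k\cap U_j)
\]
is null in $T$. Here $f_1,f_2,\dots$ are the maps of Lemma \ref{lem:holonomy}. The set $E$ is Borel, because each $Y_k\cap U_j$ is $\sigma$-compact. Suppose that $\mu(E)>0$. By splittability and inner regularity, $E$ contains a compact set $F$ with $\mu(F)>0$, any two distinct points of which are at distance $\dF\geq2L$.

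Fix $k\geq L$ and consider the Borel sets $A_j:=Y_k\cap f_j^{-1}(F)$. Since $F\subset E$, we have $F=\bigcup_jf_j(A_j)$. If $\pb\in A_i\cap A_j$, then $f_i(\pb)$ and $f_j(\pb)$ are points of $F$ at distance $<2L$, so they are equal. Hence the disjoint sets $A_j':=A_j\setminus\bigcup_{i<j}A_i$ still satisfy $F=\bigcup_jf_j(A_j')$. The pieces of $Y_k$ of dimension $<r$ have null images. On the other pieces we use the area formula and $f_j^*(\eta_{|T})=\eta$, and obtain
\[
\mu(F)\leq\sum_j\mu\bigl(f_j(A'_j)\bigr)\leq\sum_j\mu(A'_j)\leq\mu(Y_k).
\]
Letting $k\to\infty$ gives $\mu(F)=0$, a contradiction.
\end{proof}

\section{Witness sets}\label{sec:witness}

A \emph{cube} is a subset $Q$ of $\DeltaPerp$ which is identified with $[0,1]^N$ by an analytic chart defined on a neighborhood of $Q$. On a cube, let $h:=|\eta|$ be the Euclidean norm of the vector of coefficients of $\eta$. The function $h$ is Lipschitz, vanishes exactly on $Q\cap\Sigma$, and is analytic elsewhere. We prove the following.

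\begin{proposition}\label{prop:witness}
For every cube $Q$ there are a constant $C$, positive numbers $c_k\to0$ and $r$-sets $Y_k$ such that $\mu(Y_k)\to0$ and
\[
\dF(\pb,Y_k)\leq C\qquad\text{for all }\pb\in Q\text{ with }h(\pb)=c_k .
\]
\end{proposition}

By \emph{definable} we mean globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. Analytic functions restricted to a cube are definable, and so is every set or map described by a first-order formula in definable data. This applies to $h$, to $dh$ and $\ker\omega^\perp$ on $Q\setminus\Sigma$, and to the tangent bundle of a definable $C^1$ submanifold. We use four standard facts; see \cite[Section 4]{dm96} for the first three and \cite{hardt,lr98} for the last.
\begin{itemize}
\item[(D1)] A definable family of nonempty sets has a definable selection.
\item[(D2)] Given a definable set $X$, a definable map $v$ on $X$ and finitely many definable subsets of $X$, there is a finite partition of $X$ into definable embedded $C^2$ submanifolds, compatible with these subsets, on each of which $v$ is $C^2$.
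\item[(D3)] If $W$ is definable and nonempty, then $\dim(\overline W\setminus W)<\dim W$.
\item[(D4)] A bounded definable set of dimension at most $e$ has finite Hausdorff measure $\Haus^e$.
\end{itemize}

\begin{lemma}\label{lem:descent}
Let $X\subset Q\setminus\Sigma$ be definable of dimension $e\geq r+2$. There is a definable set $X'\subset Q\setminus\Sigma$ of dimension $<e$ with the following property. Every point of $X$ is joined to $X'$ by a Lipschitz path in $Q\setminus\Sigma$, tangent to $\fol$ and of Euclidean length at most $\sqrt N$, along which $h$ is constant.
\end{lemma}

\begin{proof}
Partition $X$ into submanifolds by (D2). At a point $\pb$ of an $e$-dimensional piece $W$, the space
\[
T_\pb W\cap\ker\omega^\perp_\pb\cap\ker d_\pb h
\]
has dimension at least $e-r-1\geq1$. By (D1) we can select in it, definably in $\pb$, a vector $v(\pb)$ whose coordinates lie in $[-1,1]$, with at least one of them equal to $1$. Refine the partition so that, on each $e$-dimensional piece, $v$ is $C^2$ and some fixed coordinate of $v$ is identically $1$. The new $e$-dimensional pieces are open in the old ones, so $v$ is tangent to them. Let $X'$ be the union of the pieces of dimension $<e$ and of the sets $(\overline W\setminus W)\setminus\Sigma$, where $W$ runs over the pieces of dimension $e$. By (D3), $\dim X'<e$.

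For points of $X'$ take the constant path. If $\pb$ lies in an $e$-dimensional piece $W$, follow the maximal forward trajectory of $v$ in $W$ from $\pb$. One coordinate increases at unit rate and stays in $[0,1]$, so the trajectory exists for a time at most $1$. It thus has length at most $\sqrt N$ and converges to a point $\pb'\in\overline W$. By maximality $\pb'\notin W$. Finally $h(\pb')=h(\pb)>0$, so $\pb'\notin\Sigma$, and $\pb'\in X'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:witness}]
Start from $Q\setminus\Sigma$ and apply Lemma \ref{lem:descent} at most $N$ times, until a definable set $X$ of dimension at most $r+1$ is reached. Put $X^c:=X\cap h^{-1}(c)$. On $Q$ the metric $g$ is comparable to the Euclidean one, so there is a constant $C$ such that $\dF(\pb,X^{h(\pb)})\leq C$ for all $\pb\in Q\setminus\Sigma$.

Since $h$ is Lipschitz, the coarea inequality \cite[2.10.25]{federer} and (D4) give
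\[
\int_0^1\Haus^r(X^c)\,dc\leq \text{const}\cdot\Haus^{r+1}(X)<\infty .
\]
As $1/c$ is not integrable at $0$, there are positive $c_k\to0$ with $c_k\Haus^r(X^{c_k})\leq1/k$. The set $Y_k:=X^{c_k}$ is definable and has finite $\Haus^r$ measure, so it is an $r$-set by (D2). On it $|\eta|=c_k$, whence $\mu(Y_k)\leq c_k\Haus^r(Y_k)\leq 1/k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

An \emph{abnormal curve} is an absolutely continuous path $\psi:[0,1]\to\DeltaPerp$ with $\dot\psi\in\ker\omega^\perp$ almost everywhere. We use the classical description of singular paths (see \cite{hsu} and \cite[Chapter 5]{montgomery}):
\begin{itemize}
\item[(A)] A nonzero covector $\pa\in T^*_{\gamma(1)}M$ annihilates the image of the differential of the end-point map at the horizontal path $\gamma$ if and only if $\gamma$ is the projection of an abnormal curve $\psi$ with $\psi(1)=\pa$.
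\end{itemize}
Fix $x\in M$, and write $\DeltaPerp_y$ for the fiber of $\DeltaPerp$ over a point $y$. We first show that three subsets of $\DeltaPerp$ are null.

\medskip\noindent
\textbf{The set $\Sigma$.} The union of $\DeltaPerp$ and the zero section is a connected analytic manifold. The form $\eta$ extends analytically to it and is not identically zero. So its zero set is null.

\medskip\noindent
\textbf{The union $Z_0$ of the leaves which meet $\DeltaPerp_x$.} The kernel of $\omega^\perp$ lies in the symplectic orthogonal of $T\DeltaPerp$, which has dimension $m$. Hence
\[
r\geq N-m=2(n-m)>\dim\DeltaPerp_x .
\]
By Lemma \ref{lem:holonomy}, applied with $L=1,2,\dots$, the intersection of $Z_0$ with a chosen section $T$ is a countable union of smooth images of open subsets of $\DeltaPerp_x$. It is therefore null in $T$, and $Z_0$ is null.

\medskip\noindent
\textbf{The set $Z_1$ of points of $\So$ joined to $\Sigma$ by an abnormal curve.} Choose countably many cubes whose interiors cover $\DeltaPerp$, and apply Proposition \ref{prop:witness} to each. Let $\pa\in Z_1$. By stopping at the first point of $\Sigma$, we get an abnormal curve $\psi$ with $\psi(0)=\pa$, $\psi([0,1))\subset\So$ and $\psi(1)\in\Sigma$. The point $\psi(1)$ is interior to one of the cubes; let $h$, $C$, $c_k$, $Y_k$ be the data of that cube. For $t<1$ close to $1$, the continuous function $h(\psi(t))$ is positive, and it tends to $0$ as $t\to1$. So it takes the value $c_k$ for every large $k$, and for these $k$
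\[
\dF(\pa,Y_k)\leq\operatorname{length}^g(\psi)+C<\infty .
\]
Thus $\pa$ belongs to the null set which Proposition \ref{prop:split} associates with the sequence $(Y_k)$. There are countably many cubes, so $Z_1$ is null.

\medskip
Now let $\gamma$ be a horizontal path of rank $m$ from $x$ to $y$. The annihilator of the image of the differential of the end-point map at $\gamma$ has dimension $n-m$. By (A) it is contained in $\DeltaPerp_y\cup\{0\}$, so it equals this space. By (A) again, every $\pa\in\DeltaPerp_y$ is the end of an abnormal curve starting in $\DeltaPerp_x$. If this curve avoids $\Sigma$, then $\pa\in Z_0$. Otherwise $\pa\in\Sigma\cup Z_1$. Therefore
\[
\DeltaPerp_y\subset\Sigma\cup Z_0\cup Z_1\qquad\text{for all }y\in\Abn^m_\Delta(x).
\]
By Fubini's theorem, the points $y$ whose whole fiber lies in a given null subset of $\DeltaPerp$ form a null subset of $M$. This proves Theorem \ref{thm:main}. \qed

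\section{Example of a non-splittable abnormal foliation}\label{sec:example}

We now prove Theorem \ref{thm:example}. As in \cite{lrt}, which builds on an example of Kupka \cite{kupka}, the singular paths will collect small vertical displacements at infinitely many scales. As in the variant of Hirsch's foliation in \cite[Section 2.2]{bpr}, the leaves will branch infinitely often within finite length. We produce both effects by the monodromy of a holomorphic Hamiltonian system.

\subsection{A Hamiltonian system}
Let $\xi=(\xi_1,\xi_2)\in\CC^2$. Denote by $H_1,\dots,H_6$ the monomials $\xi_1^2,\xi_1\xi_2,\xi_2^2$ and their products with $i$, and by $H_7,\dots,H_{10}$ the monomials $\xi_1^3,\xi_2^3$ and their products with $i$. Let $D:=\CC\setminus\{1,\dots,10\}$. For a parameter $\delta>0$, define on $D\times\CC^2$
\[
H(t,\xi):=\sum_{j=1}^{10}\frac{H_j(\xi)}{2\pi i\,(t-j)},\qquad
\beta:=\tfrac12(\xi_1\,d\xi_2-\xi_2\,d\xi_1)+\delta H\,dt .
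\]
Write $X_H:=(\partial_{\xi_2}H,-\partial_{\xi_1}H)$. Over a path $\sigma\mapsto t(\sigma)$ in $D$, consider the following system for $(\xi,z)\in\CC^2\times\R$:
\begin{equation}\label{eq:system}
\dot\xi=\delta\,\dot t\,X_H(t,\xi),\qquad
\dot z=-\frac\delta2\,\re\sum_{j=7}^{10}\frac{\dot t\,H_j(\xi)}{2\pi i\,(t-j)} .
\end{equation}
The vector $\partial_t+\delta X_H$ lies in the kernel of $d\beta=d\xi_1\wedge d\xi_2+\delta\,dH\wedge dt$, and the value of $\beta$ on it is $\delta\bigl(H-\frac12\xi_1\partial_{\xi_1}H-\frac12\xi_2\partial_{\xi_2}H\bigr)$. By Euler's identity, solutions of \eqref{eq:system} therefore satisfy
\begin{equation}\label{eq:char}
(\dot t,\dot\xi)\in\ker d\beta,\qquad \dot z=\re\beta(\dot t,\dot\xi).
\end{equation}

\begin{lemma}\label{lem:loops}
There are $\delta>0$, $\kappa\in(0,1)$ and finitely many smooth loops $[0,1]\to D$ based at $0$ with the following property. For every initial point in
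\[
G:=\bigl\{(\xi,z)\ \big|\ 0<|\xi|\leq\delta,\ |z|\leq|\xi|^3\bigr\},
\]
the solution of \eqref{eq:system} over one of these loops is defined on $[0,1]$, ends in $G$, and satisfies $|\xi(1)|\leq\kappa|\xi(0)|$ and $|\xi(\sigma)|\leq2|\xi(0)|$ for all $\sigma$.
\end{lemma}

\begin{proof}
Put $\rho:=|\xi(0)|\leq\delta$ and replace $(\xi,z)$ by $(\xi/\rho,z/\rho^3)$. This preserves the function $\phi:=z^2/|\xi|^6$ and moves the initial point to a point $q$ of the compact set $K:=\{|\xi|=1,\ |z|\leq1\}$. The only change in \eqref{eq:system} is that the terms of $\dot\xi$ coming from $H_7,\dots,H_{10}$ are multiplied by $\rho$. Fix a loop with winding numbers $k_j$ about the points $j$. For small $\delta$, the rescaled solution over it stays within $O(\delta)$ of $q$, and so it ends at
\begin{equation}\label{eq:expansion}
q+\delta V(q)+O(\delta^2),\qquad
V:=\Bigl(\sum_{j=1}^{6}k_jX_{H_j},\ -\frac12\sum_{j=7}^{10}k_j\re H_j\Bigr).
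\end{equation}
These estimates are uniform in $q\in K$ and $\rho\leq\delta$.

Let $q_0\in K$. Since $\xi\neq0$ at $q_0$, the linear map $(k_j)\mapsto V(q_0)$ from $\R^{10}$ to $\CC^2\times\R$ is onto. Consider the $(k_j)$ for which, at $q_0$, the derivative of $|\xi|$ along $V$ is negative and, in case $\phi(q_0)=1$, so is that of $\phi$. They form a nonempty open cone, which contains an integer point. Choose a loop with these winding numbers. By \eqref{eq:expansion} there is $c>0$ such that, for all $q\in K$ near $q_0$ and all small $\delta$, the end-point satisfies $0<|\xi|\leq1-c\delta$ and $\phi\leq1$. It remains to cover $K$ by finitely many such neighborhoods and then to fix $\delta$ small enough for all of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
Fix $\delta$ and $\kappa$ as in Lemma \ref{lem:loops}. On $\CC^4$, with coordinates $(s,w,v)\in\CC\times\CC\times\CC^2$, let
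\[
P(s,w):=s\prod_{j=1}^{10}(w-js),\qquad t:=w/s,\qquad \xi:=P(s,w)\,v .
\]
Then $(s,t,\xi)\in\CC^*\times D\times\CC^2$ are coordinates on $\{P\neq0\}$, and
\begin{equation}\label{eq:inverse}
w=st,\qquad v=\frac{\xi}{s^{11}P(1,t)} .
\end{equation}
In the variables $(s,w,v)$ the form $\beta$ is polynomial, because $P$ divides $H_j(Pv)$ and
\[
\frac{dt}{t-j}=\frac{d(w-js)}{w-js}-\frac{ds}{s}.
\]
On $\CC^4\times\R=\R^9$ we set $\theta:=dz-\re\beta$ and $\Delta:=\ker\theta$.

Lift the coordinate vector fields of $\R^8$ to $\Delta$. Their iterated brackets include all the fields $f\partial_z$, where $f$ is a partial derivative of any order of a coefficient of $\re d\beta$. Since $\re d\beta$ is a nonzero polynomial form, some such $f$ is a nonzero constant. Hence $\Delta$ is bracket generating. On $\DeltaPerp=\{p\,\theta\mid p\neq0\}$ we have, up to sign, $\omega^\perp=dp\wedge\theta+p\,d\theta$. So if a horizontal path is tangent to $\ker d\theta$, its lift with $p=1$ is abnormal, and the path has rank $8$ by (A). By \eqref{eq:char}, a solution of \eqref{eq:system}, together with an \emph{arbitrary} smooth function $s(\sigma)\neq0$, gives a horizontal path tangent to $\ker d\theta$.

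Start at a point with $t=0$, $(\xi,z)\in G$ and $s\neq0$. Apply Lemma \ref{lem:loops} on each time interval $[k,k+1]$, $k=0,1,\dots$, and take $s(\sigma):=\kappa^{\sigma/12}s(0)$. Then $t$ moves with bounded speed in a compact subset of $D$, while $\xi$, $z$ and their derivatives are $O(\kappa^\sigma)$. By \eqref{eq:inverse}, the point $(s,w,v,z)$ and its velocity are $O(\kappa^{\sigma/12})$. The path thus has finite length and converges to the origin of $\R^9$.

Finally, let $\mathcal O$ be the set of points $(s,t,\xi,z)$ with $s\neq0$ and $|t|<1$ for which the solution of \eqref{eq:system} over the segment from $t$ to $0$ exists and ends in the interior of $G$. This set is open and nonempty. From a point of $\mathcal O$, follow that solution with $s$ constant, and then the path just constructed. Reversed and parametrized with constant speed on $[0,1]$, this is a Lipschitz horizontal path from the origin which is tangent to $\ker d\theta$. Hence $\mathcal O\subset\Abn^8_\Delta(0)$. \qed

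\medskip
By Theorem \ref{thm:main}, the abnormal foliation of this distribution is not splittable for any Riemannian metric on $\DeltaPerp$.

\end{document}
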